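\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\T{\mathbf{T}}
\def\A{\mathbb{A}}
\def\OL{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\V{\mathcal{V}}
\def\m{\mathfrak{m}}
\def\a{\mathfrak{a}}
\def\Zbar{\overline{\Z}}
\def\Qbar{\overline{\Q}}
\def\Fbar{\overline{\F}}
\def\rhobar{\overline{\rho}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\Gal{\mathrm{Gal}}
\def\Frob{\mathrm{Frob}}
\def\disc{\mathrm{disc}}
\def\ad{\mathrm{ad}}
\def\Rloc{R^{\mathrm{loc}}}
\def\Rpat{R^{\mathrm{pat}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{df}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Semistable modularity lifting without finite ramification}
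\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove a modularity lifting theorem for ordinary Galois representations which are not assumed to be unramified almost everywhere. If $\rho$ has finite image, let $Q(\rho)$ be the product of the primes $\ell\ne p$ above which $\rho$ ramifies. If $\rho$ is $p$-adic, put $Q_N(\rho)=Q(\rho \bmod p^N)$. The usual hypothesis is that $Q_N(\rho)$ is bounded. We allow it to grow like a power of $N$.

\begin{theorem}\label{thm:bianchi}
Let $F$ be an imaginary quadratic field, let $p\ge 7$ be unramified in $F$, and let $\rhobar:G_F\to\GL_2(\Fbar_p)$ be continuous and irreducible on $G_{F(\zeta_p)}$. There is a constant $\delta>0$, depending only on $F$ and $\rhobar$, with the following property. Let
$$\rho:G_F\longrightarrow \GL_2(\Zbar_p)$$
be a continuous lift of $\rhobar$ such that:
\begin{enumerate}
\item For $v|p$, the representation $\rho|D_v$ is ordinary and semistable, with distinct Hodge--Tate weights.
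\item For $v\nmid p$, the representation $\rho|I_v$ is unipotent.
\item $Q_N(\rho)\le N^{\delta}$ for all large $N$.
\end{enumerate}
Then $\rho$ is ramified at only finitely many primes, and is potentially modular. If $\rhobar$ comes from an ordinary cohomological cusp form, then $\rho$ is modular.
\end{theorem}

Calegari \cite[Theorem 1.2]{Cal} proved a modularity lifting theorem of this shape for $p>2$, assuming that $Q_N(\rho)$ is bounded, that $\rho$ is crystalline with determinant a power of the cyclotomic character, and that a conjecture on local--global compatibility holds. An unconditional theorem for $\GL_n$ over CM fields was proved in \cite[Theorem 6.1.2]{ACC}. Later papers weaken the conditions on $\rhobar$ or at $p$: see \cite{AKT,CN}, and \cite{Tho,DT} for totally real fields. The modularity of all elliptic curves over imaginary quadratic fields is announced in \cite{OAI}. All of these results concern finitely ramified representations. That hypothesis cannot just be deleted. Ramakrishna \cite{Ram} constructed infinitely ramified surjections $G_\Q\to\GL_2(\Z_p)$, and there are such examples which are potentially semistable at $p$ \cite{KLR}. Khare and Rajan \cite{KR} showed that the ramified primes of a semisimple representation have density zero. Theorem~\ref{thm:bianchi} is a bound in the other direction: an infinite amount of ramification cannot arrive too slowly.

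Theorem~\ref{thm:bianchi} is a consequence of a lifting theorem at finite precision. Its input is a representation modulo $p^N$ with no given lift to characteristic zero, and its output is a cusp form. Call such a representation \emph{semistable of weight $\lambda$} if its restriction to each $D_v$ has a lift to $\Zbar_p$ which is ordinary of weight $\lambda$ when $v|p$, and unipotent on inertia when $v\nmid p$. Call $\rhobar$ \emph{good} if it satisfies the conditions on the residual image in \cite[Theorem 6.1.2]{ACC}. These conditions are recalled in \S\ref{ss:assumptions}, and they hold in the situation of Theorem~\ref{thm:bianchi}.

\begin{theorem}\label{thm:main}
Let $F$ be an imaginary CM field, and let $\rhobar:G_F\to\GL_n(\Fbar_p)$ be good and ordinarily automorphic. There are positive integers $A$ and $D$, depending only on $F$ and $\rhobar$, with the following property. Let
$$\rho:G_F\longrightarrow\GL_n(\Zbar_p/p^N)$$
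be a continuous lift of $\rhobar$ which is semistable of weight $\lambda$. Put $H=Q(\rho)(|\lambda|+2)$, and suppose that $N>H^A$. Then there is a cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ of weight $\lambda$, unramified outside $pDQ(\rho)$, such that
$$r(\pi)\simeq\rho \mod p^{\,N-H^A}.$$
\end{theorem}

The loss of precision is thus independent of $N$, and polynomial in the level and the weight. This controls how long a prime can wait before it ramifies.

\begin{theorem}\label{thm:ram}
Let $F$ be an imaginary CM field and let $\rhobar:G_F\to\GL_n(\Fbar_p)$ be good. Suppose either that $\rhobar$ is ordinarily automorphic or that $F$ is quadratic. There are positive integers $A$ and $D$, depending only on $F$ and $\rhobar$, such that the following hold for every continuous lift $\rho:G_F\to\GL_n(\Zbar_p)$ which is ordinary of weight $\lambda$ at all $v|p$ and unipotent on $I_v$ for all $v\nmid p$.
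\begin{enumerate}
\item If $\rho$ ramifies above a prime $\ell\nmid pDQ_N(\rho)$, then
$$N\le \big(Q_N(\rho)(|\lambda|+2)\big)^A\log\ell.$$
\item If $Q_N(\rho)\le N^{1/(2A)}$ for all large $N$, then $\rho$ is finitely ramified and potentially automorphic. It is automorphic if $\rhobar$ is ordinarily automorphic.
\end{enumerate}
\end{theorem}

A version without semistability, which contains the automorphy assertion of \cite[Theorem 6.1.2]{ACC} for imaginary CM fields, is given in Corollary~\ref{cor:general}.

\medskip

The proof plays the patching method of \cite{CG,ACC} against an archimedean estimate. A representation modulo $p^N$ will usually have no global lift of the same level and weight. Its local lifts, however, define a point in characteristic zero of the \emph{patched} deformation ring. This point lies in the support of the patched complex, and so $\rho$ occurs in cohomology modulo $p^N$. The nilpotent ideals present in the construction of Galois representations cost nothing here. On the other hand, the torsion in cohomology and the congruences between cusp forms are measured by nonzero algebraic numbers of controlled degree and height. Once $N$ exceeds the resulting bounds, $\rho$ has to be close to a single cusp form.

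Two difficulties remain. The first is that Taylor's method \cite{Tay} for non-minimal lifts, and the known cases of local--global compatibility, require a base change which depends on all the primes dividing $Q(\rho)$. We show in \S\ref{sec:bc} that it can be made with bounded degree and polynomial discriminant. The second is that the estimates for cohomology must then be uniform in the field. We obtain them in \S\ref{sec:size} from a convex cover of Ash's well-rounded retract.

Several of these ideas have a history. Proving modularity one power of $p$ at a time goes back to Khare \cite{Kha}. Thorne \cite{Tho} proves that finitely ramified representations close enough to a modular one are modular. The bound for torsion in terms of the size of a complex is due to Gabber and Soul\'e \cite{Sou}, and nerves of covers were used to bound the topology of arithmetic manifolds by Gelander \cite{Gel}. Lemma~\ref{lem:sep} is a form of the Faltings--Serre method.

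\begin{remark}
We expect that $N^\delta$ can be replaced by any function of subexponential growth, but we have not been able to prove this. We do not treat $p=3,5$ in Theorem~\ref{thm:bianchi}. Our residual modularity hypothesis asks for a cusp form, as in \cite{ACC}, whereas \cite{Cal} allows a torsion class. However, the finiteness assertion in Theorem~\ref{thm:bianchi} needs no modularity hypothesis. For $p\ge7$, it therefore allows condition (3) to replace finite ramification in \cite[Theorem 1.2]{Cal} as well.
\end{remark}

\subsection{Notation}

Fix an isomorphism $\iota:\Qbar_p\simeq\C$ and normalize the valuation by $v_p(p)=1$. We write $D_v\supset I_v$ for decomposition and inertia groups, $q_v$ for the order of the residue field, and $\Frob_v$ for geometric Frobenius. The Artin map sends uniformizers to geometric Frobenius elements. The ring $\OL$ is the ring of integers of a finite extension of $\Q_p$, enlarged whenever convenient. None of our constants depend on it.

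A \emph{weight} $\lambda$ consists of integers $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n}$ for each $\tau:F\to\Qbar_p$, and $|\lambda|=\max|\lambda_{\tau,i}|$. The same letter denotes the induced weight for an extension of $F$. For $v|p$, a representation of $D_v$ is \emph{ordinary of weight $\lambda$} if it is conjugate to an upper triangular one whose $i$th diagonal character is given on the whole of $\OL_{F_v}^\times$ by
\begin{equation}\label{eq:char}
x\longmapsto\prod_{\tau:F_v\to\Qbar_p}\tau(x)^{-(\lambda_{\tau,n+1-i}+i-1)}.
\end{equation}
Condition (1) of Theorem~\ref{thm:bianchi} means that this holds for some $\lambda$.

Cuspidal representations are always regular algebraic. We write $r(\pi)$ for the Galois representation attached to $\pi$ and $\iota$ \cite{HLTT,Sch}. By Varma \cite{Var}, it is compatible with the local Langlands correspondence at $v\nmid p$ up to semisimplification, and is unramified at such $v$ if $\pi_v$ is. We call $\rhobar$ \emph{ordinarily automorphic} if it is the reduction of $r(\pi_0)$ for an $\iota$-ordinary cuspidal $\pi_0$.

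The height $h(\alpha)$ of an algebraic number is its absolute logarithmic height. For $\alpha\neq0$ we have Liouville's inequality
\begin{equation}\label{eq:liouville}
|v_p(\alpha)|\log p\le[\Q(\alpha):\Q]\,h(\alpha).
\end{equation}

\subsection{Local systems and Hecke operators}

Let $L$ be an imaginary CM field and $K\subset\GL_n(\widehat{\OL}_L)$ a neat open subgroup. As in \cite{ACC}, we put
$$X_K=\GL_n(L)\backslash\big(\mathcal{C}/\R_{>0}\times\GL_n(\A_L^\infty)/K\big),$$
where $\mathcal C$ is the convex cone of positive definite Hermitian forms on $L^n\otimes_\Q\R$. Let $\V_\lambda$ be the tensor product over $\tau:L\to\Qbar_p$ of the algebraically induced $\OL$-modules of highest weight $\lambda_\tau$. It defines a local system on $X_K$.

Given a finite set $S$ of places, containing those above $p$ and outside which $K$ is maximal, let $\T=\OL[T_{w,1},\dots,T_{w,n},T_{w,n}^{-1}:w\notin S]$ be the abstract Hecke algebra. An $n$-dimensional representation $\rho$ of $G_{L,S}$ over an $\OL$-algebra defines a homomorphism $\theta_\rho$ from $\T$ to that algebra, by
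$$\det(X-\rho(\Frob_w))=X^n+\sum_{i=1}^n(-1)^iq_w^{i(i-1)/2}\theta_\rho(T_{w,i})X^{n-i}.$$
We write $\m$ for the kernel of $\theta_{\rhobar}$.

\section{Galois representations modulo $p^N$}

\subsection{Assumptions}\label{ss:assumptions}

A continuous representation $\rhobar:G_F\to\GL_n(\Fbar_p)$ is \emph{good} if $p>n\ge2$ and:
\begin{enumerate}
\item $\rhobar$ is irreducible, and $\rhobar(G_{F(\zeta_p)})$ is enormous in the sense of \cite[\S6.2]{ACC}.
\item $\rhobar(\sigma)$ is scalar for some $\sigma\in G_F\smallsetminus G_{F(\zeta_p)}$.
\item $\rhobar$ is decomposed generic. That is, some prime $\ell\ne p$ splits completely in $F$, and for all $v|\ell$ the representation $\rhobar$ is unramified at $v$, with Frobenius eigenvalues satisfying $\alpha_i/\alpha_j\ne\ell$ for $i\ne j$.
\end{enumerate}
Let $\Omega$ be the Galois closure over $\Q$ of the field $F(\rhobar,\zeta_p)$. If $M/\Q$ is Galois and $M\cap\Omega\subset F$, then $\rhobar|G_{FM}$ is again good. Indeed, $G_{FM}$ surjects onto $\Gal(\Omega/F)$, and the prime in (3) can be replaced by one which has the same Frobenius class in $\Gal(\Omega/\Q)$ and splits completely in $M$.

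Until the end of \S\ref{ss:descent}, we fix a good $\rhobar$ and an $\iota$-ordinary cuspidal $\pi_0$ giving rise to it. Let $D$ be the product of the primes $\ell\ne p$ above which $\pi_0$ ramifies. \emph{All implied constants depend only on $F$, $\rhobar$ and $\pi_0$.}

\begin{df}\label{df:adm}
Let $L/F$ be a solvable Galois CM extension, and let $S=S_p\sqcup\Sigma\sqcup S_a$ be a finite set of finite places of $L$, where $S_p$ is the set of places above $p$. The pair $(L,S)$ is admissible if:
\begin{enumerate}
\item[(a)] $\rhobar|G_L$ is good. The base change of $\pi_0$ to $L$ has Iwahori-fixed vectors at all finite places, and is unramified outside $S_p\cup\Sigma$.
\item[(b)] Every rational prime which lies below $S$ or ramifies in $L$ splits in an imaginary quadratic subfield of $L$.
\item[(c)] If $w\in S_p$ lies above the place $v$ of $F$, then $\rhobar|D_w$ is trivial, $[L_w:\Q_p]>n(n+1)/2+1$, and $N_{L_w/F_v}$ kills the $p$-power roots of unity of $L_w$.
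\item[(d)] The set $\Sigma$ is stable under complex conjugation. If $w\in\Sigma$, then $\rhobar|D_w$ is trivial and $q_w\equiv1\bmod p$.
\item[(e)] The set $S_a$ contains places of two distinct residue characteristics. If $w\in S_a$, then $\rhobar$ is unramified at $w$, $\rhobar(\Frob_w)$ is scalar, and $q_w\not\equiv1\bmod p$.
\end{enumerate}
\end{df}

To such a pair we attach the neat subgroup $K$ whose component at $w$ is the Iwahori subgroup for $w\in\Sigma$, the pro-$w$ Iwahori subgroup for $w\in S_p\cup S_a$, and $\GL_n(\OL_{L_w})$ otherwise.

\subsection{Patched complexes}

Let $(L,S)$ be admissible. Let $\Lambda$ be the power series ring over $\OL$ which parametrizes $n$-tuples of characters of the pro-$p$ part of $\prod_{w|p}\OL_{L_w}^\times$ that are trivial on torsion. By (c), the characters \eqref{eq:char} define a point $\psi_\lambda:\Lambda\to\OL$ for every weight $\lambda$ of $F$.

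We use the following local lifting rings from \cite[\S6.2]{ACC}. For $w\in S_p$ we take the ordinary ring $R_w^{\det,\mathrm{ord}}$. For $w\in\Sigma$ we take the ring of lifts on which inertia has characteristic polynomial $(X-1)^n$. For $w\in S_a$ we impose no condition. Their completed tensor product $\Rloc$ is a $\Lambda$-algebra. Let $R$ be the corresponding deformation ring of $\rhobar|G_{L,S}$. It is an algebra over both $\Lambda$ and $\T$.

\begin{prop}[\cite{ACC}]\label{prop:patch}
There exist:
\begin{itemize}
\item a power series ring $S_\infty$ over $\Lambda$, with augmentation ideal $\a$, and a power series ring $R_\infty$ over $\Rloc$;
\item a bounded complex $P_\infty$ of finite free $S_\infty$-modules, a commutative $S_\infty$-subalgebra $T_\infty\subset\mathrm{End}_{D(S_\infty)}(P_\infty)$, a homomorphism $\T\to T_\infty$, and a nilpotent ideal $I\subset T_\infty$;
\item an $S_\infty\otimes_\OL\T$-algebra $\Rpat$, a surjection of $\Lambda$-algebras $R_\infty\to\Rpat$, and surjections of $S_\infty\otimes_\OL\T$-algebras $\Rpat\to T_\infty/I$ and $\Rpat\to R$, where $\a$ acts as zero on $R$.
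\end{itemize}
They have the following properties.
\begin{enumerate}
\item The map $\Rloc\to R$ classifies the local restrictions of the universal deformation, in suitable bases.
\item For every weight $\lambda$ of $F$, the complex $P_\lambda=(P_\infty/\a)\otimes_{\Lambda,\psi_\lambda}\OL$ is $\T$-equivariantly isomorphic, up to shift, to the $\OL$-dual of the direct summand $R\Gamma(X_K,\V_\lambda)^{\mathrm{ord}}_\m$ of $R\Gamma(X_K,\V_\lambda)$.
\item Let $x:R_\infty\to\OL$ be a point above $\psi_\lambda$ whose local representations at $S_p$ are ordinary of weight $\lambda$. Then $x$ factors through $T_\infty/I$ and lies in the support of $H^*(P_\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
This is what is constructed in the proof of \cite[Theorem 6.6.2]{ACC}, and we explain how to read it off. The base change of $\pi_0$ is cuspidal and $\iota$-ordinary (\cite[Proposition 6.5.13]{ACC} and \cite[Lemma 5.7]{Ger}), and Definition~\ref{df:adm} gives the other hypotheses of \cite[\S6.6.1]{ACC}. The construction depends only on these data.

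For the $m$th Taylor--Wiles set one has a framed deformation ring $R_m$, which is a quotient of $R_\infty$, and a Hecke algebra $T_m$ acting on a perfect complex. There are $S_\infty$-linear surjections $R_m\to R$ and $R_m\to T_m/I_m$, where the ideals $I_m$ have bounded degree of nilpotence. Both surjections respect the Hecke operators away from $S$ and the Taylor--Wiles set. In \cite[\S6.4]{ACC}, the objects $P_\infty$, $T_\infty$ and $I$ are defined as inverse limits of ultraproducts of finite quotients. The map $R_\infty\to T_\infty/I$ is defined through the corresponding limit of the rings $R_m$, and this limit is our $\Rpat$. An element of $\T$ involves finitely many places, and these are not in the $m$th Taylor--Wiles set once $m$ is large. It therefore defines compatible elements of $\Rpat$ and $T_\infty$. This gives the listed objects and (1).

Part (2) is Hida's control theorem together with independence of the weight, in the form given in \cite[\S6.6]{ACC}. For (3), the proof of \cite[Theorem 6.6.2]{ACC} verifies the hypotheses of \cite[Proposition 6.3.8]{ACC}. That proposition says that the support of $H^*(P_\infty)$ contains every irreducible component of $\mathrm{Spec}\,R_\infty$ of maximal dimension. At $w\in S_p$, the point $x$ factors through the ring $R_w^{\triangle}$ of lifts admitting an ordinary flag. These rings, and the local rings at $\Sigma\cup S_a$, are equidimensional of the maximal dimension, with generic points of characteristic zero \cite[\S6.2]{ACC}. Hence $x$ lies on such a component.
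\end{proof}

\subsection{Occurrence in cohomology}

\begin{prop}\label{prop:occur}
Let $(L,S)$ be admissible. Let $\rho:G_F\to\GL_n(\OL/p^N)$ be a lift of $\rhobar$ which is semistable of weight $\lambda$, and suppose that $\rho|G_L$ is unramified outside $S_p\cup\Sigma$. If $t\in\T$ annihilates $H^*(P_\lambda/p^N)$, then $\theta_\rho(t)=0$.
\end{prop}

\begin{proof}
Choose lifts of $\rho|D_w$ for $w\in S$ as in the definition of semistability. We may assume that they are defined over $\OL$. Their existence shows that $\rho|G_L$ defines a map $R\to\OL/p^N$ above $\psi_\lambda$. Consider the composite
$$R_\infty\longrightarrow\Rpat\longrightarrow R\longrightarrow\OL/p^N.$$
By Proposition~\ref{prop:patch}(1), suitable conjugates of our local lifts define a lift to $\OL$ of its restriction to $\Rloc$. Lifting the images of the power series variables arbitrarily, we obtain a lift $x:R_\infty\to\OL$ above $\psi_\lambda$. By Proposition~\ref{prop:patch}(3), it comes from a point $y:T_\infty\to\OL$ in the support of some $H^i(P_\infty)$. Since $R_\infty\to\Rpat$ is surjective, the two maps $\Rpat\to\OL/p^N$ defined by $y$ and by $\rho$ are equal. Hence
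$$y(\a)\subset p^N\OL,\qquad y(t)\equiv\theta_\rho(t)\bmod p^N\quad(t\in\T).$$

Put $P'=P_\infty\otimes_{S_\infty,y}\OL$. The first of these relations gives a $\T$-equivariant identification $P'/p^N=P_\lambda/p^N$. The complex $P'$ is obtained from $P_\infty$ by dividing successively by the members $f$ of a regular sequence contained in $\ker y$. At each step there is a $T_\infty$-linear injection $H^i(P)/f\hookrightarrow H^i(P/f)$. By Nakayama's lemma, $y$ remains in the support at each step, so it lies in the support of $H^i(P')$. The torsion-free quotient of $H^i(P')$ therefore contains a primitive vector on which $\T$ acts through $y$.

Now $t$ annihilates $H^i(P')/p^N\subset H^i(P'/p^N)$. Applying it to this vector gives $y(t)\equiv0\bmod p^N$.
\end{proof}

\section{Base change with small discriminant}\label{sec:bc}

We first record a form of the effective Chebotarev theorem.

\begin{lemma}\label{lem:cheb}
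Let $L$ be a number field of degree $O(1)$, let $L'/L$ be a finite Galois extension, and let $B$ be a squarefree positive integer. Every conjugacy class of $\Gal(L'/L)$ contains $\Frob_w$ for some place $w\nmid B$ of residue degree one over $\Q$, unramified in $L'$, with
$$\log q_w=O\big(\log|\disc L'|+[L':\Q]\log 2B\big).$$
\end{lemma}

\begin{proof}
Without the condition $w\nmid B$, the bound $q_w\le2|\disc L'|^{O(1)}$ is \cite[Theorem 1.1]{LMO}. Apply this to $L'(\zeta_r,B^{1/r})/L$, where $r$ is the least prime greater than $[L:\Q]$. Every place of $L$ dividing $B$ ramifies in this extension.
\end{proof}

\begin{prop}\label{prop:bc}
Let $Q$ be a squarefree positive integer prime to $p$. There is an admissible pair $(L,S)$ such that:
\begin{enumerate}
\item $\Sigma$ is the set of places dividing $DQ$, and $S_a$ is stable under $\Gal(L/F)$.
\item $[L:\Q]=O(1)$, and both $|\disc L|$ and $\prod_{w\in S}q_w$ are at most $(2Q)^{O(1)}$.
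\end{enumerate}
\end{prop}

\begin{proof}
We begin with choices that do not depend on $Q$. Put $f=[F:\Q]!\cdot[\Omega:F]$. There is a geometrically connected Galois cover $Y\to\mathbf P^1_\Q$ with group $\Z/f\Z$ \cite[\S4.2]{SerT}. After twisting by a character $G_\Q\to\Z/f\Z$, we may suppose that some unramified rational fibre is split. There is then a bounded open interval $J\subset\R$ over which all fibres are unramified and totally real. By the Chebotarev theorem for curves over finite fields, there is an $\ell_0\ge p$ such that, for each prime $\ell>\ell_0$, the cover has good reduction and some unramified point $t_\ell\in\F_\ell$ has Frobenius of order $f$.

By \cite[Lemma 4.1.2]{CHT}, there are totally real solvable Galois extensions $M_0/\Q$, linearly disjoint from $\Omega$, with prescribed Galois completions at finitely many primes. Choose these completions so large that the following hold over $FM_0$:
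\begin{itemize}
\item the base change of $\pi_0$ has Iwahori-fixed vectors everywhere;
\item condition (c) holds;
\item $\rhobar|D_w$ is trivial and $q_w\equiv1\bmod p$ whenever $w$ lies above a prime $\ell\ne p$ with $\ell\le\ell_0$ or $\ell|D$.
\end{itemize}
Each requirement is inherited by further extensions. The norm condition in (c) holds for an unramified extension of sufficiently divisible degree, because $F_v^{\mathrm{ur}}$ contains only finitely many $p$-power roots of unity. Finally, fix a prime $\ell_1>\ell_0$ which splits completely in $\Omega M_0$.

Now let $Q'$ be the product of the primes $\ell>\ell_0$ dividing $\ell_1Q$. There is a rational number $t\in J$, with numerator and denominator $O(Q')$, such that $t\equiv t_\ell\bmod\ell$ for all $\ell|Q'$. To find one, take a large enough denominator congruent to $1$ modulo $Q'$, and use the Chinese remainder theorem for the numerator. The fibre of $Y$ at $t$ is a totally real cyclic field $M$ of degree $f$ in which every $\ell|Q'$ is inert. Its discriminant is bounded by a fixed power of the numerator and denominator of $t$, up to a constant, and so is $(2Q)^{O(1)}$. The behaviour of $\ell_1$ shows that $M\cap\Omega M_0=\Q$.

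For (b) we use three imaginary quadratic fields, as in \cite[\S6.5]{ACC}. Let $P$ be $8$ times the product of the primes which divide $pDQ$ or ramify in $\Omega M_0M$. By Linnik's theorem there are primes $a,b,c\le(2Q)^{O(1)}$ with
$$a\equiv-1\bmod P,\qquad b\equiv-1\bmod Pa,\qquad c\equiv-1\bmod Pb,\qquad c\equiv1\bmod a.$$
The primes dividing $P$ split in $\Q(\sqrt{-a})$, and so does $c$, because $\Q(\sqrt{-a})\subset\Q(\zeta_a)$. Also $a$ splits in $\Q(\sqrt{-b})$, and $b$ splits in $\Q(\sqrt{-c})$. Put
$$M'=M_0M(\sqrt{-a},\sqrt{-b},\sqrt{-c}),\qquad L=FM'.$$
The degree and discriminant of $L$ are as required. Since $a,b,c$ are distinct and unramified in $\Omega M_0M$, we have $M'\cap\Omega=\Q$. So $\rhobar|G_L$ is good, and (a) and (c) hold.

For (d), it remains to consider $w|v|\ell$, where $v$ is a place of $F$, $\ell|Q'$ and $\ell\nmid D$. The residue degree of $w$ over $\ell$ is divisible by $f$, so its residue degree over $v$ is divisible by $[\Omega:F]$. As $F(\rhobar,\zeta_p)/F$ is unramified at $v$, the place $w$ splits completely in $L(\rhobar,\zeta_p)$, which is what we need.

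Finally, apply Lemma~\ref{lem:cheb} twice to $L(\rhobar,\zeta_p)/L$, with an element $\sigma$ as in condition (2) of \S\ref{ss:assumptions}. This gives two places of degree one and norm $(2Q)^{O(1)}$ which satisfy (e), and whose residue characteristics are distinct and prime to $Pabc$. These residue characteristics split in every quadratic subfield of $L$. Take $S_a$ to be the set of $\Gal(L/F)$-conjugates of the two places.
\end{proof}

\section{The size of the cohomology}\label{sec:size}

In this section $(L,S)$ is the pair attached to $Q$ by Proposition~\ref{prop:bc}, $\lambda$ is a weight of $F$, and $H=Q(|\lambda|+2)$. The discriminant of $L$, the index of $K$ and the rank of $\V_\lambda$ are all at most $H^{O(1)}$. Let $\widetilde L$ be the Galois closure of $L$ over $\Q$. It has degree $O(1)$.

\subsection{Torsion}

\begin{prop}\label{prop:torsion}
The rank of $H^*(X_K,\V_\lambda)$ is at most $H^{O(1)}$. Its torsion submodule is killed by $p^e$ for an integer $e\le H^{O(1)}$.
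\end{prop}

\begin{proof}
Put $G=\GL_n(L)$ and $r=n[L:\Q]$. By Minkowski's second theorem, $\OL_L$ has a $\Z$-basis $(\omega_j)$ all of whose complex embeddings have absolute value at most $H^{O(1)}$. By summing over the infinite places, we regard the elements of $\mathcal C$ as real quadratic forms. A coset $gK$ determines a lattice $\LL_g=L^n\cap g\widehat{\OL}_L^n$, and a lattice $g_p\V_\lambda\subset\V_\lambda[1/p]$. The group $H^*(X_K,\V_\lambda)$ is the $G$-equivariant cohomology of
$$Z=\mathcal C\times\GL_n(\A_L^\infty)/K$$
with coefficients $g_p\V_\lambda$ on the component indexed by $gK$.

\medskip\noindent\emph{A convex cover.} Let $W\subset Z$ be the set of pairs $(\phi,gK)$ such that $\phi$ has minimum $1$ on $\LL_g\smallsetminus\{0\}$ and the minimal vectors span $L^n$ over $L$. This set is $G$-stable, and is a deformation retract of $Z$ by Ash's theorem \cite{Ash}.

A \emph{frame} is a pair $(gK,b)$, where $b$ is an ordered $\Z$-basis of $\LL_g$. The group $G$ acts freely on frames. Given $B>1$, let $U(gK,b)$ be the convex open set of those $(\phi,gK)$ for which all eigenvalues of the Gram matrix of $\phi$ in the basis $b$ lie in $(B^{-1},B)$.

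For a suitable $B\le H^{O(1)}$, which we now fix, the union $U$ of these sets contains $W$. Indeed, let $(\phi,gK)\in W$. Multiplying $n$ independent minimal vectors by the $\omega_j$ gives $r$ vectors of length at most $H^{O(1)}$ which are independent over $\Q$. So $\LL_g$ has a basis consisting of vectors of length at most $H^{O(1)}$. This bounds the eigenvalues of the Gram matrix from above. Their product is bounded from below by Minkowski's first theorem, and the claim follows.

Since $W\subset U\subset Z$, the group $H^*(X_K,\V_\lambda)$ is a direct summand of the equivariant cohomology of $U$. All intersections in our cover are convex, and $G$ acts freely on frames. So the latter cohomology is computed by the complex $C^\bullet$ of $G$-invariant \v Cech cochains. Here $C^j$ has one summand $g_p\V_\lambda$ for each $G$-orbit of tuples $(gK,b_0,\dots,b_j)$ with $\bigcap_i U(gK,b_i)\neq\emptyset$. We need only the degrees $j\le\dim X_K+1=O(1)$.

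\medskip\noindent\emph{The number of orbits.} If $U(gK,b)$ is nonempty, the integer matrices of the $\omega_j$ in the basis $b$ have entries of size at most $H^{O(1)}$. These matrices determine the pair $(\LL_g,b)$ up to the action of $G$. A given lattice arises from $[\GL_n(\widehat\OL_L):K]$ cosets $gK$. Hence there are at most $H^{O(1)}$ orbits of such frames. If $U(gK,b_0)$ meets $U(gK,b_i)$, the integer matrix expressing $b_i$ in terms of $b_0$ has operator norm at most $B$. So there are at most $H^{O(1)}$ orbits of tuples, and this proves the bound on the rank.

\medskip\noindent\emph{The differentials.} Call a frame \emph{normalized} if the lexicographically first $L$-basis of $L^n$ contained in $b$ is the standard basis $(e_i)$. Represent each orbit of tuples by the unique tuple with $(gK,b_0)$ normalized. The vectors $\omega_je_i$ then have $b_0$-coordinates of size at most $H^{O(1)}$. It follows that $\OL_L^n\subset\LL_g$ has index at most $H^{O(1)}$. By Cramer's rule, the members of $b_0$, and hence of $b_1$, have coordinates in $L$ of height $O(\log H)$. So if $\gamma\in G$ normalizes $(gK,b_1)$, the entries of $\gamma^{\pm1}$ have height $O(\log H)$.

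With these representatives, $C^j[1/p]$ is a sum of copies of $\V_\lambda[1/p]$. Each face map is given by the identity or by one of these elements $\gamma^{\pm1}$. Up to a power of the determinant, each tensor factor of $\V_\lambda$ has the following model over $\Z$. It is the module of integer polynomials in $n^2$ variables, of a given degree $O(H)$, which are semi-invariant under a Borel subgroup. This module is cut out by linear equations with integer coefficients of size $O(H)$. It therefore has a $\Z$-basis whose coefficients have height at most $H^{O(1)}$. The group acts by linear substitutions. By Cramer's rule again, the matrices of the differentials of $C^\bullet[1/p]$ in the resulting bases have entries in $\widetilde L$ of height at most $H^{O(1)}$.

These matrices have size at most $H^{O(1)}$, so their minors also have height at most $H^{O(1)}$. By \eqref{eq:liouville}, their nonzero elementary divisors with respect to the lattices $\bigoplus\V_\lambda$ have valuations bounded in absolute value by $H^{O(1)}$. The bound on $[\LL_g:\OL_L^n]$ and the Cartan decomposition give
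$$p^{u}\V_\lambda\subset g_p\V_\lambda\subset p^{-u}\V_\lambda$$
with $u\le H^{O(1)}$. So the same bound on elementary divisors holds with respect to the lattices $C^j$. The torsion in $H^{j+1}(C^\bullet)$ is the torsion in the cokernel of $C^j\to C^{j+1}$, and the proposition follows.
\end{proof}

\subsection{Congruences between cusp forms}

Let $\mathcal A$ be the set of cuspidal representations $\Pi$ of $\GL_n(\A_L)$ of weight $\lambda$ such that $\Pi^K\ne0$ and $r(\Pi)$ lifts $\rhobar|G_L$.

\begin{lemma}\label{lem:height}
Let $\Pi\in\mathcal A$. The eigenvalues of the $T_{w,i}$ on $\Pi$, for all places $w$ where $\Pi$ is unramified, lie in one number field of degree at most $H^{O(1)}$. The eigenvalue of $T_{w,i}$ has height $O(H\log q_w)$.
\end{lemma}

\begin{proof}
By \cite[Th\'eor\`eme 3.13]{Clo}, the conjugate of the finite part of $\Pi$ by $\sigma\in\mathrm{Aut}(\C)$ is the finite part of a cuspidal representation of the conjugate weight. If $\sigma$ fixes $\widetilde L$, this representation contributes to $H^*(X_K,\V_\lambda)\otimes\C$. Proposition~\ref{prop:torsion} thus bounds the number of conjugates, which gives the first assertion.

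Each conjugate becomes unitary after twisting by $|\det|^s$ for a real number $s=O(H)$. So all complex conjugates of the eigenvalue have absolute value at most $q_w^{O(H)}$. The coefficient system has a model over $\OL_{\widetilde L}$. At any level which is maximal at $w$, the operator $q_w^{u}T_{w,i}$ acts on the cohomology of this model for some integer $u=O(H)$. So $q_w^u$ times the eigenvalue is an algebraic integer.
\end{proof}

\begin{lemma}\label{lem:sep}
There is a positive integer $s\le H^{O(1)}$ with the following property. If $\Pi,\Pi'\in\mathcal A$ and $\theta_{r(\Pi)}\equiv\theta_{r(\Pi')}\bmod p^s$, then $r(\Pi)\simeq r(\Pi')$.
\end{lemma}

\begin{proof}
Let $k$ be a fixed finite field of definition of $\rhobar$. Let $R'$ be the universal deformation ring of $\rhobar|G_{L,S}$ over $W(k)$, with no local conditions. The field $L(\rhobar)$ has bounded degree and discriminant at most $H^{O(1)}$. So its class number is at most $H^{O(1)}$, and it has $O(\log H)$ places above $S$. Class field theory and inflation--restriction give
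$$\dim_k H^1(G_{L,S},\ad\,\rhobar)=O(\log H).$$
Thus the ring $R''=R'/(p,\m_{R'}^2)$ has order at most $H^{O(1)}$. Let $L'/L$ be the extension cut out by the universal representation over $R''$. Its degree, and the product of the rational primes which ramify in it, are at most $H^{O(1)}$. By Hensel's bound for the different \cite[\S1]{SerC}, we have $\log|\disc L'|\le H^{O(1)}$.

By Lemma~\ref{lem:cheb}, every conjugacy class of $\Gal(L'/L)$ contains $\Frob_w$ for some $w\notin S$ with $\log q_w\le H^{O(1)}$. The ring $R'$ is topologically generated by traces \cite{Car}. So the traces of these Frobenius elements generate $R''$, and hence they topologically generate $R'$. If $r(\Pi)\not\simeq r(\Pi')$, the eigenvalues of $T_{w,1}$ on $\Pi$ and $\Pi'$ must then differ for one of these $w$. By Lemma~\ref{lem:height}, their difference has degree and height at most $H^{O(1)}$. Now apply \eqref{eq:liouville}.
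\end{proof}

\section{The argument}

\subsection{A cusp form over $L$}

Let $\rho$ be a lift of $\rhobar$ modulo $p^N$ which is semistable of weight $\lambda$. We keep the notation of \S\ref{sec:size}, with $Q=Q(\rho)$.

\begin{prop}\label{prop:overL}
There is an integer $A_0=O(1)$ with the following property. If $N>H^{A_0}$, then there is a $\Pi\in\mathcal A$, unramified outside $pDQ$, such that
$$r(\Pi)\simeq\rho|G_L\mod p^{\,N-H^{A_0}}.$$
\end{prop}

\begin{proof}
Since $\rhobar|G_L$ is irreducible, only cuspidal cohomology contributes to $H^*(X_K,\V_\lambda)_\m[1/p]$; see \cite[Theorem 2.4.10]{ACC} and its proof. So $\T$ acts semisimply on $H^*(P_\lambda)[1/p]$, through distinct characters $\theta_1,\dots,\theta_m$ which come from members of $\mathcal A$. We may assume that they take values in $\OL$. Let $e$ and $s$ be as in Proposition~\ref{prop:torsion} and Lemma~\ref{lem:sep}. The integers $m$, $e$ and $s$ are at most $H^{O(1)}$. Choose $A_0$ so that $H^{A_0}\ge2e+ms$.

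There are exact sequences
\begin{equation}\label{eq:ses}
0\longrightarrow H^i(P_\lambda)/p^N\longrightarrow H^i(P_\lambda/p^N)\longrightarrow H^{i+1}(P_\lambda)[p^N]\longrightarrow0,
\end{equation}
and $p^e$ kills the torsion in $H^*(P_\lambda)$. If $m=0$, then $p^{2e}$ kills the middle terms, and Proposition~\ref{prop:occur} gives $N\le2e$. Hence $m\ge1$.

By Lemma~\ref{lem:sep}, at most one $\theta_i$ is congruent to $\theta_\rho$ modulo $p^s$. After renumbering, we can choose $t_i\in\T$ for $2\le i\le m$ with $\theta_i(t_i)\not\equiv\theta_\rho(t_i)\bmod p^s$. For any $t\in\T$, the element
$$t'=(t-\theta_1(t))\prod_{i=2}^m(t_i-\theta_i(t_i))$$
kills $H^*(P_\lambda)[1/p]$. So $p^et'$ kills $H^*(P_\lambda)$, and by \eqref{eq:ses} the element $p^{2e}t'$ kills $H^*(P_\lambda/p^N)$. Proposition~\ref{prop:occur} gives $p^{2e}\theta_\rho(t')=0$ in $\OL/p^N$. Therefore
$$\theta_\rho(t)\equiv\theta_1(t)\mod p^{\,N-2e-ms}.$$
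Let $\Pi\in\mathcal A$ give rise to $\theta_1$. By the Chebotarev theorem, the traces of $r(\Pi)$ and $\rho|G_L$ satisfy the same congruence. By \cite{Car}, so do the representations, after conjugation.

It remains to see that $\Pi$ is unramified at $w\in S_a$. Since $\rhobar(\Frob_w)$ is scalar and $q_w\not\equiv1\bmod p$, every lift of $\rhobar|D_w$ is unramified, and no two of its Frobenius eigenvalues have ratio $q_w$. By \cite{Var}, the Langlands parameter of $\Pi_w$ has the same two properties. They force its monodromy operator to vanish.
\end{proof}

\subsection{Descent}\label{ss:descent}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=[L:F]$, and choose $A=O(1)$ with $H^A\ge H^{A_0}+s+v_p(d)$. Suppose that $N>H^A$, and put $N'=N-H^{A_0}$. Let $\Pi$ be as in Proposition~\ref{prop:overL}. Conjugate $r=r(\Pi)$ so that it takes values in $\GL_n(\OL)$ and is congruent to $\rho|G_L$ modulo $p^{N'}$.

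The level $K$ and the weight are stable under $\Gal(L/F)$, so this group acts on $\mathcal A$. The conjugates of $r$ by elements of $G_F$ have the same characteristic polynomials as $r$ modulo $p^{N'}$, because $\rho$ is defined on $G_F$. As $N'\ge s$, Lemma~\ref{lem:sep} shows that they are all isomorphic to $r$.

For $g\in G_F$ there is thus a matrix $B_g\in\GL_n(\OL)$ with $r(gxg^{-1})=B_gr(x)B_g^{-1}$ for all $x\in G_L$. By Schur's lemma modulo $p^{N'}$, we can scale it so that $B_g\equiv\rho(g)\bmod p^{N'}$. Make these choices on coset representatives, with $B_1=1$, and put $B_{gx}=B_gr(x)$ for $x\in G_L$. Then $B_gB_{g'}=z(g,g')B_{gg'}$ for a $2$-cocycle $z$ on $\Gal(L/F)$ with values in $1+p^{N'}\OL$. The cocycle $d\log z$ is the coboundary of a cochain with values in $p^{N'}\OL$. Dividing by $d$ and exponentiating, we see that $z$ is the coboundary of a cochain with values in $1+p^{N'-v_p(d)}\OL$. Rescaling the $B_g$ by this cochain gives an extension $\widetilde r$ of $r$ to $G_F$ with
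$$\widetilde r\equiv\rho\mod p^{\,N-H^A}.$$
Since $r$ is irreducible and $L/F$ is a solvable CM extension, solvable descent \cite[Proposition 6.5.13]{ACC} gives a cuspidal $\pi$ of weight $\lambda$, with base change $\Pi$, such that $\widetilde r\simeq r(\pi)$.

Let $v\nmid pDQ$. The group $\widetilde r(I_v)$ is finite, because $r$ is unramified above $v$. It lies in the torsion-free group $1+pM_n(\OL)$, because $\rho$ is unramified at $v$. So it is trivial, and by \cite{Var} the parameter of $\pi_v$ is trivial on inertia. Its monodromy operator vanishes since $\Pi$ is unramified above $v$. Hence $\pi_v$ is unramified.
\end{proof}

\subsection{Ramified primes}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Suppose first that $\rhobar$ is ordinarily automorphic. For (1), put $H=Q_N(\rho)(|\lambda|+2)$. We may assume that $N>H^{A_0}$. Apply Proposition~\ref{prop:overL} to $\rho\bmod p^N$. The resulting $\Pi$ is unramified above $\ell$. A nontrivial unipotent action of inertia remains nontrivial on open subgroups, so $\rho|G_L$ is ramified at some $w|\ell$. Let $\varphi\in D_w$ be a lift of Frobenius. For a matrix $X$ with eigenvalues $\alpha_1,\dots,\alpha_n$, put
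$$\Delta(X)=\prod_{i,j}(\alpha_i-q_w\alpha_j).$$
This is a fixed integer polynomial in $q_w$ and the coefficients of the characteristic polynomial of $X$.

The monodromy operator of $\rho|D_w$ is nonzero, so $\Delta(\rho(\varphi))=0$. Hence $\Delta(r(\Pi)(\varphi))$ is divisible by $p^{N-H^{A_0}}$. On the other hand, it is nonzero, since the Satake parameters of a cuspidal representation satisfy $|\alpha_i/\alpha_j|<q_w$ \cite[Corollary 2.5]{JS}. By Lemma~\ref{lem:height}, it has degree at most $H^{O(1)}$ and height $O(H\log\ell)$. So \eqref{eq:liouville} gives
$$N-H^{A_0}\le H^{O(1)}\log\ell,$$
which proves (1).

For (2), suppose that $\rho$ ramifies above infinitely many primes $\ell$. For all but finitely many of them, $\ell\nmid pD$ and there is a largest $N=N(\ell)\ge1$ with $\ell\nmid Q_N(\rho)$. These integers tend to infinity with $\ell$. Since $Q_{N+1}(\rho)\ge\ell\,Q_N(\rho)$, part (1) gives
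$$N\le(|\lambda|+2)^AQ_{N+1}(\rho)^A\le(|\lambda|+2)^A(N+1)^{1/2}$$
for large $\ell$, which is absurd. So $\rho$ is finitely ramified. A finitely ramified ordinary lift of a good, ordinarily automorphic $\rhobar$ is automorphic, by \cite[Theorem 6.1.2]{ACC}.

Now suppose instead that $F$ is quadratic. By Qian \cite[Theorem 1.1 and the proof of Theorem 1.4]{Qia}, there is a Galois CM extension $F'/F$, with $F'\cap\Omega=F$, over which $\rhobar$ is ordinarily automorphic. The field $F'$ is stable under $G_F$ and under complex conjugation, so it is Galois over $\Q$. By \S\ref{ss:assumptions}, $\rhobar|G_{F'}$ is good. The integer $Q_N(\rho|G_{F'})$ divides $Q_N(\rho)$, and $\rho$ and $\rho|G_{F'}$ ramify above the same primes $\ell\ne p$. So the theorem for $\rho$ follows from the first case, applied over $F'$.
\end{proof}

\begin{cor}\label{cor:general}
Let $F$ and $\rhobar$ be as in Theorem~\ref{thm:ram}. Let $\rho:G_F\to\GL_n(\Zbar_p)$ be a continuous lift of $\rhobar$ which, for each $v|p$, is conjugate on $D_v$ to an upper triangular representation whose diagonal characters agree with \eqref{eq:char} on an open subgroup of $\OL_{F_v}^\times$. If $\log Q_N(\rho)=o(\log N)$, then the conclusions of Theorem~\ref{thm:ram}(2) hold.
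\end{cor}

\begin{proof}
After replacing $F$ by the field $F'$ above if necessary, we may assume that $\rhobar$ is ordinarily automorphic. For $v\nmid p$, the eigenvalues of inertia are roots of unity, by Grothendieck's monodromy theorem. If $v\nmid pQ_1(\rho)$, they are congruent to $1$ modulo $p$, and so equal to $1$. Only finitely many places remain. By \cite[Lemma 4.1.2]{CHT}, there is a totally real solvable Galois extension $M/\Q$, linearly disjoint from $\Omega$, such that $\rho|G_{FM}$ satisfies the local conditions of Theorem~\ref{thm:ram}. That theorem shows that $\rho$ is finitely ramified, and \cite[Theorem 6.1.2]{ACC} applies.
\end{proof}

\subsection{Two-dimensional representations}

\begin{proof}[Proof of Theorem~\ref{thm:bianchi}]
By Theorem~\ref{thm:ram}, it suffices to show that $\rhobar$ is good.

An irreducible finite subgroup of $\GL_2(\Fbar_p)$ is adequate for $p\ge7$ \cite{GHTT}. In dimension two this implies that it is enormous, since a non-scalar semisimple element is regular.

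By Dickson's classification, the projective image of $\rhobar$ has no cyclic quotient of order greater than $3$. The group $\Gal(F(\zeta_p)/F)$ is cyclic of order $p-1\ge6$. So some element with scalar image moves $\zeta_p$.

Finally, consider the proportion of elements of $\rhobar(G_{F(\zeta_p)})$ which have a repeated eigenvalue. It is at most $1/4$ if the projective image has order prime to $p$. Otherwise the projective image is $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$, and the proportion is at most $2q/(q^2-1)<1/2$. Let $c$ be a complex conjugation. There is then a $g\in G_{F(\zeta_p)}$ such that $\rhobar(g)$ and $\rhobar(cgc)$ both have distinct eigenvalues. Any prime with Frobenius $g$ in $\Gal(\Omega/\Q)$ shows that $\rhobar$ is decomposed generic.
\end{proof}

In weights which support no cusp forms, Theorem~\ref{thm:main} becomes a quantitative non-existence statement. No modularity hypothesis is needed for it.

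\begin{cor}
Let $F$, $p$ and $\rhobar$ be as in Theorem~\ref{thm:bianchi}. There is a constant $A$, depending only on $F$ and $\rhobar$, with the following property. Suppose that $\lambda_{\tau,1}-\lambda_{\tau,2}$ takes different values at the two embeddings of $F$. If $\rho$ is a lift of $\rhobar$ modulo $p^N$ which is semistable of weight $\lambda$, then $N\le\big(Q(\rho)(|\lambda|+2)\big)^A$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} over the field $F'$ from the proof of Theorem~\ref{thm:ram}. By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, there is no cuspidal representation of weight $\lambda$ over $F'$.
\end{proof}

\end{document}
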